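\documentclass[12pt]{amsart}
\usepackage{amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newenvironment{enumeratea}
{\begin{enumerate}[\upshape (a)]}
{\end{enumerate}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ov}{\overline}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title[Torsion representations and good reduction]{
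   On torsion Galois representations and
   varieties with good reduction
}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction} \label{s.intro}

Our subject is the Galois action on the $p$-power torsion in the \'etale
cohomology of varieties with good reduction at $p$. Let $K$ be a complete
discretely valued field of mixed characteristic $(0,p)$ with perfect
residue field, and let $X$ be smooth and projective over $\cO_K$. For
$\ell\ne p$ the groups $\HH^i(X_{\ov K},\ZZ_\ell)$ are unramified, torsion
included, while $\HH^i(X_{\ov K},\QQ_p)$ is crystalline (\cite{Fa},
\cite{Ts}). We ask what good reduction imposes on the torsion of
$\HH^i(X_{\ov K},\ZZ_p)$, and on its finite subquotients.

When the degree or the weights are fixed there are strong restrictions.
Fontaine, in \cite{Fo}, bounded the ramification of finite flat group
schemes. Caruso and Liu, in \cite{CL}, bounded the ramification of a
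quotient of two lattices in a semistable representation in terms of its
exponent and of the Hodge--Tate weights. In the last section of their paper
they raised the converse problem: can every $p$-power torsion
representation of the Galois group of $K$ be written as a quotient of two
lattices in a crystalline, or at least semistable, representation?

Later Gao and Liu showed that it can when $K$ is finite over $\QQ_p$
(\cite[Theorem~3.3.2]{GL}); they point out that their method needs a finite
residue field. For the same fields Emerton and Gee proved that
representations modulo $p$ have crystalline lifts of the same dimension
(\cite{EGe}). Over number fields, Guralnick, Harris and Katz realized
residual representations as constituents of automorphic ones after an
extension of the ground field (\cite{GHK}), and Nikoloski and Patrikis have
constructed geometric lifts of representations modulo $p^m$ under
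hypotheses that include oddness (\cite{NP}).

Here we solve the problem for every residue field, in a geometric form and
over much more general bases. Let $A$ be a normal noetherian domain of
characteristic zero with $p$ in its Jacobson radical. We prove that every
$p$-power torsion local system on $\spec A[1/p]$ is a direct summand of the
integral cohomology of a smooth projective $A$-scheme
(Theorem~\ref{thm.summand}); as far as we know this is new already for
$A=\ZZ_p$. We also prove that it is a quotient of two lattices in the
rational cohomology of such a scheme (Theorem~\ref{thm.lattice}). This
gives the answer to the question of Caruso and Liu, together with its
analogues for local systems and for number fields
(Theorem~\ref{thm.crys}). A last result (Theorem~\ref{thm.hyp}) says, for
example, that all of $\ov\QQ_p$ is cut out by the mod $p$ cohomology of
smooth hypersurfaces over $\ZZ_p$.

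The proofs use no deformation theory of Galois representations. The fixed
locus of a $p$-group acting on a smooth $A$-scheme need not be smooth, and
we show that its generic fiber can be made to dominate any given finite
\'etale cover of $\spec A[1/p]$. Isolated fixed points are visible in the
cohomology of the quotient stack through their Euler classes, as in the
classical localization theorem (see \cite{Qu}). We then pass from the stack
to a scheme by cutting with generic hypersurfaces that miss the points with
nontrivial stabilizer. This last technique is due to Serre (\cite{Se}); it
was developed for quotient stacks by Kresch and Vistoli (\cite{KV}), and it
is the source of the examples in \cite[Section~2]{BMS} and \cite{ABM}. We
need it also in a form where the hypersurfaces pass through points with
wild stabilizers. For a Bertini theorem at fixed points in characteristic
zero, see \cite[Section~9]{RY}.

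\section{Results} \label{s.results}

Fix a prime $p$; the case $p=2$ is allowed. Throughout, $A$ is a normal
noetherian domain of characteristic zero all of whose maximal ideals
contain $p$. We write $K$ for its fraction field and $\Gal_K$ for
$\Gal(\ov K/K)$. For a scheme $X$ over $A$ we set
$\ov X=X\otimes_A\ov K$.

By a \emph{torsion representation} we mean a finite abelian $p$-group with
a continuous action of $\pi_1(\spec A[1/p])$. As $A$ is normal, this group
is a quotient of $\Gal_K$; it is all of $\Gal_K$ when $A$ has dimension
one. If $X$ is smooth and proper over $A$, then every finite subquotient of
$\HH^i(\ov X,\ZZ_p)$ is a torsion representation, by smooth and proper base
change. Our first two theorems are converses of this fact.

\begin{thm} \label{thm.summand}
For every torsion representation $M$ there are an integer $i$ and a smooth
projective $A$-scheme $X$, with geometrically connected fibers, such that
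$M$ is isomorphic to a direct summand of the $\Gal_K$-module
$\HH^i(\ov X,\ZZ_p)$.
\end{thm}

\begin{thm} \label{thm.lattice}
For every torsion representation $M$ killed by $p^m$ there are an integer
$i$, a smooth projective $A$-scheme $X$ with $\HH^*(\ov X,\ZZ_p)$
torsion-free, and $\Gal_K$-stable lattices
\[
p^m\,\HH^i(\ov X,\ZZ_p)\subseteq L'\subseteq L\subseteq\HH^i(\ov X,\ZZ_p)
\]
such that $M\cong L/L'$.
\end{thm}

The crystalline comparison theorem then gives the following.

\begin{thm} \label{thm.crys}
Let $K_0$ be a complete discretely valued field of mixed characteristic
$(0,p)$ with perfect residue field.
\begin{enumeratea}
\item Every finite $p$-primary $\Gal_{K_0}$-module is a quotient of two
lattices in a crystalline representation.

\item On the rigid generic fiber of a smooth affine $p$-adic formal scheme
over $\cO_{K_0}$, every \'etale local system of finite abelian $p$-groups
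is a quotient of a torsion-free crystalline $\ZZ_p$-local system.

\item If $K$ is a number field, every finite $p$-primary $\Gal_K$-module is
a quotient of two lattices in a representation $\HH^i(X_{\ov K},\QQ_p)$,
with $X$ smooth and projective over $K$, which is crystalline at all places
above $p$.
\end{enumeratea}
\end{thm}

\begin{remark}
For finite residue fields, part (a) is the theorem of Gao and Liu. The
degree $i$ in Theorem~\ref{thm.lattice} has to grow with the ramification
of $M$, by \cite{CL}. We make no attempt to minimize it, and we do not
recover the bounds on Hodge--Tate weights given in \cite{GL}. Our lattices
have much larger rank than $M$, so they are not lifts in the sense of
\cite{EGe} or \cite{NP}.
\end{remark}

If one only asks for the field cut out by the representation, then
hypersurfaces suffice. The next statement applies to any discrete valuation
ring of mixed characteristic $(0,p)$, and to the semilocalization at $p$ of
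the ring of integers of a number field.

\begin{thm} \label{thm.hyp}
Suppose that $A$ has dimension one, and let $K_1\subset\ov K$ be a finite
extension of $K$. Then for some $e$ there is a hypersurface
$X\subset\PP^{e+1}_A$, smooth over $A$, such that every element of $\Gal_K$
acting on $\HH^e(\ov X,\FF_p)$ by a scalar is the identity on $K_1$.
\end{thm}

\section{Proofs of results}

Given a finite group $G$ of order $q$ and an integer $n\ge1$, let
$\PP=\PP(G,n)$ be the projective space of dimension $nq$ with coordinates
$x_0$ and $x_{g,i}$, for $g\in G$ and $1\le i\le n$. The group fixes $x_0$
and acts by $h\cdot x_{g,i}=x_{hg,i}$. Over any ring, the sums over the
orbits of monomials are a basis of the invariant forms; in particular,
invariant forms can be lifted from a quotient ring. The affine space
\[
\Delta=\{x_0=1,\ x_{g,i}=t_i\text{ for all }g,i\}\subset\PP,
\]
with coordinates $t_1,\dots,t_n$, is fixed pointwise. Call its origin $o$.
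Let $s_1,\dots,s_{nq}$ be the elementary symmetric functions of the $n$
sets of variables $\{x_{g,i}\}_{g\in G}$. They are invariant forms, and $o$
is their only common zero.

We start with a Bertini theorem that allows wild stabilizers.

\begin{lemma} \label{lem.bertini}
Let $k=\ov\FF_p$. Let $(w_j)$ be a finite family of invariant forms of
degree $a$ on $\PP_k$, with common zero locus $E$, and let
$\Phi_1,\dots,\Phi_c$ be invariant forms of degree $a+2q$. For generic
invariant forms $b_{ij}$ of degree $2q$, the scheme defined by the forms
\[
F_i=\Phi_i+\sum_j b_{ij}w_j,\qquad 1\le i\le c,
\]
is smooth of codimension $c$ at each of its closed points that lies outside
$E$ and has a $p$-group as stabilizer. Given a closed subset $R\subset\PP_k$
of dimension less than $c$, the generic such scheme is also disjoint from
$R\smallsetminus E$.
\end{lemma}

\begin{proof}
Let $H\subseteq G$ be a $p$-subgroup and set $r=n[G:H]$. Since $H$ has no
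nontrivial character over $k$, its fixed locus is a linear space $\PP^r$,
which meets $\{x_0=0\}$ in a $\PP^{r-1}$. Let $Q$ be the set of points
outside $E$ with stabilizer $H$ and with $x_0\ne0$ (respectively $x_0=0$),
and put $\delta=r$ (respectively $\delta=r-1$). Thus $\dim Q\le\delta$.

For $x\in Q$, let $\Theta_x\subseteq\fm_x/\fm_x^2$ be the image of
$\sum_{h\in H}h$. We claim that $\dim\Theta_x\ge\delta$. As an $H$-module,
$\fm_x/\fm_x^2$ is the hyperplane of linear forms vanishing at $x$. The
space of all linear forms is the sum of $kx_0$ and of a free $kH$-module of
rank $r$, and on the latter $\sum h$ has rank $r$. So $\sum h$ has rank at
least $r-1$ on the hyperplane. If $x_0(x)\ne0$, the hyperplane is a
complement to $kx_0$, hence is itself free of rank $r$. This proves the
claim.

Choose $j$ with $w_j(x)\ne0$, and a linear form $\ell$ with no zero on the
orbit of $x$. Put $\nu=\prod_{g}g\ell$. Every element of $\fm_x/\fm_x^2$ is
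the class of $\psi/\nu^2$ for some form $\psi$ of degree $2q$ that vanishes
to second order at the other points of the orbit: multiply a linear form
vanishing at $x$ by the squares of at most $q-1$ suitable linear forms and
by a power of $\ell$. Then
\[
\sum_{g\in G}g\psi/\nu^2\equiv\sum_{h\in H}h(\psi/\nu^2)\pmod{\fm_x^2}.
\]
Therefore, as $b$ runs over the invariant forms of degree $2q$, the classes
of $b/\nu^2$ in $\cO_x/\fm_x^2$ fill a subspace containing
$k\oplus\Theta_x$.

Let $\cB$ be the affine space of all families $(b_{ij})$. Consider the
triples $(x,\lambda,b)\in Q\times\PP^{c-1}\times\cB$ such that every $F_i$
vanishes at $x$ and $\sum\lambda_iF_i$ vanishes to second order at $x$. Fix
$(x,\lambda)$ and divide the $F_i$ by $w_j\nu^2$. By the previous
paragraph, the conditions on $b$ are affine linear of rank at least
$c+\delta$. So the set of triples has dimension at most
\[
\delta+(c-1)+\dim\cB-(c+\delta)<\dim\cB,
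\]
and it does not dominate $\cB$. There are finitely many sets $Q$, so the
first assertion follows from the Jacobian criterion. For the second, passing
through any given point outside $E$ imposes $c$ independent conditions
on~$b$.
\end{proof}

Generic forms need not be defined over $\FF_p$. To deal with this, call a
domain $A'$ with $A\subseteq A'\subset\ov K$ a \emph{small extension} if it
is finite \'etale over $A$ of degree prime to $p$. Such a ring satisfies our
standing hypotheses.

\begin{lemma} \label{lem.small}
\begin{enumeratea}
\item Every nonempty open subset of $\mathbb{A}^N_{\ov\FF_p}$ has a point
with coordinates in a finite field $k'$ that admits a homomorphism
$k'\to A'/pA'$ for some small extension $A'$.

\item Let $A'$ be a small extension with fraction field $K'$, let $X$ be
smooth and projective over $A'$, and let $\Lambda$ be $\ZZ_p$ or $\ZZ/p^m$.
Let $M$ be a torsion representation whose restriction to $\Gal_{K'}$ is a
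direct summand (respectively a subquotient) of
$\HH^i(X\otimes_{A'}\ov K,\Lambda)$. Then $X$ is smooth and projective over
$A$, and $M$ is a direct summand (respectively a subquotient) of
$\HH^i(X\otimes_A\ov K,\Lambda)$.
\end{enumeratea}
\end{lemma}

\begin{proof}
The union of the fields $\FF_{p^r}$ with $r$ prime to $p$ is infinite, so
the open set has a point over one of them, say $k'=\FF_p[T]/(\bar f)$ with
$f\in\ZZ[T]$ monic. The discriminant of $f$ is a unit in $A$. Hence
$A[T]/(f)$ is a product of normal domains, finite \'etale over $A$, and one
of these has degree prime to $p$. This gives (a).

In (b), the second cohomology group is induced from the first. Since
$[K':K]$ is prime to $p$, the module $M$ is a direct summand of the module
induced from its restriction.
\end{proof}

We will also use the following consequence of properness: a closed subset
of $\PP_{A'}$ is empty if it misses the fibers over the maximal ideals, all
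of which contain $p$. So smoothness of a complete intersection, and
freeness of a group action on it, can be checked modulo $p$.

The next lemma is the main construction.

\begin{lemma} \label{lem.fixed}
Let $B$ be a nonzero finite \'etale $A[1/p]$-algebra. There are an
elementary abelian $p$-group $G$ of order $q>1$, an integer $n\ge1$, a small
extension $A'$, a complete intersection $X\subset\PP(G,n)_{A'}$ and a finite
$\Gal_K$-stable set $\Sigma\subset\Delta(\ov K)$ with the following
properties.
\begin{enumeratea}
\item $X$ is smooth over $A'$, of codimension $n$, and is defined by $n$
invariant forms of the same degree $D>q$.

\item $\Sigma$ has at least five elements, and an element of $\Gal_K$ that
fixes $\Sigma$ pointwise fixes every $A$-algebra homomorphism $B\to\ov K$.

\item Every $x\in\Sigma$ lies on $X\otimes_{A'}\ov K$, and the tangent space
to this variety at $x$ has no nonzero $G$-invariant vector.
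\end{enumeratea}
If $B$ is generated by one element, we can take $n=1$ and $A'=A$.
\end{lemma}

\begin{proof}
Choose generators $y_1,\dots,y_n$ of $B$ over $A[1/p]$. After scaling by a
power of $p$, each $y_i/p$ is integral over $A$. Then
$B_0=A[y_1,\dots,y_n]$ is finite over $A$, and the $y_i$ are nilpotent in
$B_0/pB_0$. Let $I$ be the kernel of $A[T_1,\dots,T_n]\to B_0$. Since
$\Omega_{B/A[1/p]}=0$, the map $I[1/p]\to B^n$ sending a polynomial to its
gradient at $y$ is surjective. Clearing denominators, we find $l\ge1$ and
$f_1,\dots,f_n\in pI$ with
\[
\frac{\partial f_i}{\partial T_j}(y)=p^l\delta_{ij}.
\]

Put $q=p^{2l+1}$ and $\theta=p^{l+1}$, so that $\theta p^l=q$ and
$\theta^2=pq$. Let $G=(\ZZ/p)^{2l+1}$ and
\[
C=B_0[t_1,\dots,t_n]/(t_i^q-\theta t_i-y_i:1\le i\le n).
\]
This algebra is finite over $A$. It is generated over $A$ by the $t_i$,
which are nilpotent in $C/pC$. So $Y=\spec C$ is a closed subscheme of
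$\Delta_A$, and we set $\Sigma=Y(\ov K)$. For $\eta\in\ov K$, the greatest
common divisor of $P=T^q-\theta T-\eta$ and $P'$ divides the linear
polynomial $qP-TP'$. Hence $P$ has at least $q-1\ge7$ distinct roots. Thus
every $A$-algebra homomorphism $B_0\to\ov K$ has at least seven extensions
to $C$, and (b) follows.

By Taylor's formula there are $h_i\in A[T_1,\dots,T_n]$ such that, in $C$,
\begin{equation} \label{eq.taylor}
f_i(t_1^q,\dots,t_n^q)=f_i(y+\theta t)=qt_i+pq\,h_i(t).
\end{equation}
Consider the invariant polynomials
\[
\varphi_i=\sum_{g}x_{g,i}+p\sum_g h_i(x_{g,1},\dots,x_{g,n})
-f_i\Bigl(\prod_g x_{g,1},\dots,\prod_g x_{g,n}\Bigr).
\]
By \eqref{eq.taylor} they vanish on $Y$, and
$\varphi_i\equiv\sum_gx_{g,i}\pmod p$.

We need more invariants vanishing on $Y$. Let $s$ be an invariant form of
positive degree in the $x_{g,i}$. Its restriction to $Y$ satisfies
$s^\mu=pz$ for some $\mu\ge1$ and $z\in C$. An equation
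$z^\rho+a_1z^{\rho-1}+\dots+a_\rho=0$ over $A$ gives
\[
s^{\mu\rho}+pa_1s^{\mu(\rho-1)}+\dots+p^\rho a_\rho=0
\]
on $Y$. Multiplying by powers of $s$, we obtain:
\begin{enumerate}
\item[$(*)$] for all large $d$ there is a monic $\chi\in A[T]$, with
$\chi\equiv T^d\pmod p$, such that $\chi(s)$ vanishes on $Y$.
\end{enumerate}

Let $a$ be a large multiple of $q!$. Applying $(*)$ to the $s_j$ and
homogenizing with $x_0$, we get invariant forms $w_j$ of degree $a$ that
vanish on $Y$, with $w_j$ congruent modulo $p$ to a power of $s_j$. Let
$\Phi_i$ be the homogenization of $\varphi_i$ in degree $D=a+2q$. The
reductions of the $w_j$ and of the $\Phi_i$ have coefficients in $\FF_p$,
and we apply Lemma~\ref{lem.bertini} to them, with $c=n$ and $E=\{o\}$. All
stabilizers are $p$-groups, so for generic $b_{ij}$ the resulting scheme is
smooth of codimension $n$ away from $o$. The same holds at $o$, where the
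equations have the independent linear parts $\sum_gx_{g,i}$.

By Lemma~\ref{lem.small}(a) we can choose the $b_{ij}$ over a finite field
that maps to $A'/pA'$, for a small extension $A'$, and then lift them to
invariant forms over $A'$. The forms $\Phi_i+\sum_jb_{ij}w_j$ now define a
scheme $X$ that satisfies (a) and contains $Y_{A'}$.

If $B$ is generated by one element, take $n=1$ and use the following
explicit equation instead. Write $x_g=x_{g,1}$ and $s=\prod_gx_g$, and take
$\chi$ as in $(*)$, with $d\ge2$ and $D=dq+1\ge\deg\varphi_1$. As
$\chi(t_1^q)=0$ in $C$, the invariant polynomial
\[
\varphi_1-\sum_gx_g\,\chi(x_g^q)+\chi(s)
\]
vanishes on $Y$. Its homogenization is congruent modulo $p$ to
\[
x_0^{D-1}\sum_gx_g-\sum_gx_g^D+x_0s^d.
\]
In characteristic $p$ the derivative of this form with respect to $x_0$ is
$s^d$. Where $s=0$, the derivative with respect to $x_g$ is
$x_0^{D-1}-x_g^{D-1}$. So at a common zero of the derivatives some $x_g$
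vanishes, then $x_0$ does, and then all coordinates do. Hence the
hypersurface is smooth over $A$.

It remains to check the second half of (c). At $x\in\Sigma$ the
differentials of the equations, in the chart $x_0=1$, give an equivariant
surjection $\ov K[G]^n\to\ov K^n$, with trivial action on the target. In
characteristic zero it remains surjective on invariants. The invariants have
dimension $n$ on both sides, so the kernel has none.
\end{proof}

For a finite group $G$ acting on a smooth quasi-projective $K$-scheme $Z$,
we write $\HH^*_G(\ov Z,-)$ for the \'etale cohomology of the stack
$[\ov Z/G]$. In any given range of degrees this is the geometric cohomology
of the smooth $K$-scheme $(Z\times U)/G$, for a suitable open subset $U$ of
a representation (see \cite{EGr}). So it carries an action of $\Gal_K$, and
has Chern classes and Gysin maps satisfying the self-intersection formula.
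For a point it is group cohomology.

We recall the cohomology of $H=(\ZZ/p^m)^\kappa$ with coefficients in
$\Lambda=\ZZ/p^m$. Let $u_1,\dots,u_\kappa\in\HH^1(H,\Lambda)$ be the
coordinates, and $v_1,\dots,v_\kappa\in\HH^2(H,\Lambda)$ their Bocksteins.
Then $\HH^*(H,\Lambda)$ is a free $\Lambda$-module, with a basis consisting
of the monomials in the $u_i$ and $v_i$ in which each $u_i$ occurs at most
once. After a choice of a generator of $\Lambda(1)$, the first Chern class
of a character of $H$ is a linear form in the $v_i$. This form is nonzero
modulo $p$ exactly when the character is nontrivial on $H[p]$. Since
$\FF_p[v_1,\dots,v_\kappa]$ is a domain, we obtain:
\begin{enumerate}
\item[$(**)$] if a representation of $H$ over $\ov K$ has no nonzero
$H[p]$-invariant vector, then its top Chern class is a polynomial in the
$v_i$ with at least one coefficient in $\Lambda^\times$.
\end{enumerate}

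\begin{lemma} \label{lem.smith}
Let $X$ and $\Sigma$ be as in Lemma~\ref{lem.fixed}, with $A$ replaced by
$A'$, and let $e=n(q-1)$ be the dimension of $\ov X$. If $\sigma\in\Gal_K$
acts on $\HH^e(\ov X,\FF_p)$ by a scalar, then it fixes $\Sigma$ pointwise.
\end{lemma}

\begin{proof}
Let $j\colon\ov X\to\ov\PP$ be the inclusion. Let $\Fil_b$ be the image of
\[
\HH^{2e}\bigl(G,\tau_{\le b}\mathrm{R}\Gamma(\ov X,\FF_p(e))\bigr)
\longrightarrow\HH^{2e}_G(\ov X,\FF_p(e)).
\]
This is the Leray filtration for $[\ov X/G]\to BG$. It is Galois stable, and
$\Fil_e/\Fil_{e-1}$ is a subquotient of
$\HH^e\bigl(G,\HH^e(\ov X,\FF_p(e))\bigr)$. Hence $\sigma$ acts on
$\Fil_e/\Fil_{e-1}$ by some $\lambda\in\FF_p^\times$.

By the weak Lefschetz theorem, $j^*$ is an isomorphism on ordinary
cohomology in degrees less than $e$. So $\Fil_{e-1}$ lies in the image of
the equivariant $j^*$. By Poincar\'e duality the Gysin map $j_*$ is an
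isomorphism on $\HH^b(\ov X,\FF_p(e))$ for $b>e$, so it induces an
isomorphism of the truncations $\tau_{>e}$. A class killed by the
equivariant $j_*$ therefore maps to zero in
$\HH^{2e}\bigl(G,\tau_{>e}\mathrm{R}\Gamma(\ov X,\FF_p(e))\bigr)$; that is,
it lies in $\Fil_e$.

Each $x\in\Sigma$ has a class $[x]\in\HH_G^{2e}(\ov X,\FF_p(e))$, and
$\sigma[x]=[\sigma x]$. The restriction of $[x]$ to any other fixed point is
zero. Its restriction to $x$ is the top Chern class of the tangent space,
which is nonzero by $(**)$ and Lemma~\ref{lem.fixed}(c).

Suppose that $\sigma x\ne x$. Choose $y\in\Sigma$ different from $x$ and
$\sigma^{-1}x$, and then $z\in\Sigma$ different from $x$, $y$, $\sigma x$
and $\sigma y$. The group $G$ acts trivially on the line joining $x$ and
$y$, so $j_*([x]-[y])=0$. Thus $[x]-[y]\in\Fil_e$, and
\[
\xi=[\sigma x]-[\sigma y]-\lambda[x]+\lambda[y]
\]
lies in $\Fil_{e-1}$. Therefore $\xi$ extends to $\ov\PP$. Since $\ov\Delta$
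is connected and $G$ acts trivially on it, $\xi$ has the same restriction to
$x$ and to $z$. But the first is $-\lambda[x]|_x\ne0$, and the second is
zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.summand}]
At first we ignore the connectedness of the fibers, so that
Lemma~\ref{lem.small}(b) allows us to replace $A$ by small extensions. Let
$p^m$, with $m\ge1$, kill $M$, and put $\Lambda=\ZZ/p^m$. Apply
Lemma~\ref{lem.fixed} to the finite \'etale algebra whose set of
$\ov K$-points is $M$, and replace $A$ by $A'$. Let $\Gamma$ be the image of
$\Gal_K$ in the group of permutations of $\Sigma$, and write
$\bar\sigma\in\Gamma$ for the image of $\sigma$. By
Lemma~\ref{lem.fixed}(b), $M$ is a $\Gamma$-module; so is
$N=\Hom(M,\Lambda)$.

We begin by realizing $M$ in the cohomology of a quotient stack. Write
$G=H[p]$, with $H=(\ZZ/p^m)^\kappa$. Let $G$ act diagonally on the power
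$X^\Sigma$, and let $\mathbf{x}\in X^\Sigma(\ov K)$ be the tautological
point. Its Galois conjugates are the points $\gamma\mathbf{x}$ for
$\gamma\in\Gamma$; they are distinct, and fixed by $G$. Let $Z$ be the
scheme of maps $z\colon H\times\Gamma\to X^\Sigma$ satisfying
$z(gh,\gamma)=gz(h,\gamma)$ for $g\in G$. It is a power of $X$, hence smooth
and projective over $A$, of relative dimension
\[
d=n(q-1)\,|\Sigma|\,|\Gamma|\,[H:G].
\]
This number is divisible by $(p-1)p^{m-1}$, so $\Lambda(d)\cong\Lambda$ as
Galois modules. The group $H\times\Gamma$ acts on $Z$ by right translation,
and we let
\[
\cG=H\times(N\rtimes\Gamma)
\]
act through this quotient.

Define $z_0\in Z(\ov K)$ by $z_0(h,\gamma)=\gamma^{-1}\mathbf{x}$. Its
stabilizer in $\cG$ is the normal subgroup $H\times N$. The subgroup $G$
acts on the power $Z$ of $X$ diagonally, and all coordinates of $z_0$ lie in
$\Sigma$. So the tangent space at $z_0$ has no nonzero $G$-invariant vector;
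the action of $N$ on it is trivial. For $\sigma\in\Gal_K$ we have
\[
\sigma(z_0)(h,\gamma)=\bar\sigma\gamma^{-1}\mathbf{x}
=z_0(h,\gamma\bar\sigma^{-1}),
\]
that is, $\sigma(z_0)=\bar\sigma^{-1}\cdot z_0$. Hence the orbit
$O=\cG\cdot z_0$ is Galois stable. Let $\iota\colon O\to\ov Z$ be the
inclusion.

Restriction to $z_0$ and the K\"unneth formula give
\begin{equation} \label{eq.kunneth}
\HH^*_\cG(O,\Lambda)=\HH^*(H\times N,\Lambda)
=\HH^*(H,\Lambda)\otimes_\Lambda\HH^*(N,\Lambda).
\end{equation}
Let us compute the Galois action. A class $\xi$ has restrictions
$\xi_w\in\HH^*(H\times N,\Lambda)$ at the points $w\in O$. They satisfy
$\xi_{\gamma\cdot w}=\gamma\cdot\xi_w$ for $\gamma\in\Gamma$, and
$(\sigma\xi)_{\sigma(w)}=\xi_w$ for $\sigma\in\Gal_K$. Therefore
\[
(\sigma\xi)_{z_0}=\xi_{\bar\sigma\cdot z_0}=\bar\sigma\cdot\xi_{z_0}.
\]
So $\Gal_K$ acts trivially on the first factor in \eqref{eq.kunneth}, and on
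the second through the action of $\Gamma$ on $N$. In particular
$\HH^1(N,\Lambda)=\Hom(N,\Lambda)=M$ as Galois modules.

Let $\beta\colon\HH^b(-,\Lambda)\to\HH^{b+1}(-,\ZZ_p)$ be the Bockstein, and
$\bar\beta$ its reduction modulo $p^m$. Put $i=2d+3$, and consider the
Galois equivariant map
\[
\alpha\colon M\longrightarrow\HH^i_\cG(\ov Z,\ZZ_p(d)),\qquad
\mu\longmapsto\iota_*\beta(u_1\otimes\mu).
\]
Let $\varepsilon\in\HH^{2d}(H,\Lambda)$ be the top Chern class of the
tangent space at $z_0$. By the self-intersection formula, the reduction of
$\iota^*\alpha(\mu)$ modulo $p^m$ is
\[
\varepsilon v_1\otimes\mu-\varepsilon u_1\otimes\bar\beta\mu.
\]
By $(**)$, some monomial of degree $d+1$ in $v_1,\dots,v_\kappa$ occurs in
$\varepsilon v_1$ with a unit coefficient. Restricting to $O$, reducing
modulo $p^m$ and taking the coefficient of this monomial in
\eqref{eq.kunneth} defines a Galois equivariant map
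\[
\HH^i_\cG(\ov Z,\ZZ_p(d))\longrightarrow\HH^1(N,\Lambda)=M.
\]
Its composite with $\alpha$ is multiplication by a unit. Hence
$M\cong M(-d)$ is a direct summand of $\HH^i_\cG(\ov Z,\ZZ_p)$.

Next we replace the stack by a scheme, following \cite{Se} and \cite{KV}.
Let $\PP'=\PP(\cG,i+2)$. No element $g\ne1$ of $\cG$ acts on the regular
representation by a scalar. So the locus $R\subset\PP'_{\ov\FF_p}$ of points
with nontrivial stabilizer has codimension at least $i+2$. Apply
Lemma~\ref{lem.bertini} with $c=\dim\PP'-(i+1)$ and
$\Phi_1=\dots=\Phi_c=0$, taking for the $w_j$ powers of $x_0$ and of the
elementary symmetric functions, all of the same degree. Then $E$ is empty
and $\dim R<c$. Using Lemma~\ref{lem.small}(a) and lifting the equations, we
obtain, after a small extension, a smooth complete intersection
$T\subset\PP'_A$ of relative dimension $i+1$ on which $\cG$ acts freely.

The quotient $W=(Z\times_AT)/\cG$ is smooth and projective over $A$. By the
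weak Lefschetz theorem, restriction from $\ov Z\times\ov{\PP'}$ to
$\ov Z\times\ov T$ is an isomorphism on cohomology in degrees at most $i$.
The same then holds for equivariant cohomology, so
\[
\HH^i(\ov W,\ZZ_p)=\HH^i_\cG(\ov Z\times\ov T,\ZZ_p)
\cong\HH^i_\cG(\ov Z\times\ov{\PP'},\ZZ_p).
\]
Since $\PP'$ has the rational fixed point $o$, the last group has
$\HH^i_\cG(\ov Z,\ZZ_p)$, and hence $M$, as a direct summand.

Finally we return to the original ring $A$ and make the fibers connected.
What we have proved, applied to $M(1)$, gives a smooth projective
$A$-scheme $W$ of pure relative dimension such that $M(1)$ is a direct
summand of some $\HH^i(\ov W,\ZZ_p)$. Embed $W$ in a projective space over
$A$ with codimension at least two, and blow it up. The result is smooth and
projective over $A$, with geometrically connected fibers. By the blow-up
formula, its cohomology in degree $i+2$ has $\HH^i(\ov W,\ZZ_p)(-1)$ as a
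direct summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.lattice}]
We may assume $m\ge1$; put $\Lambda=\ZZ/p^m$. It is enough to exhibit $M$ as
a subquotient of a cohomology group, with coefficients in $\Lambda$, of a
smooth projective scheme whose $\ZZ_p$-cohomology is torsion-free. By
Lemma~\ref{lem.small}(b) we may replace $A$ by a small extension. Take $X$
and $\Sigma$ from Lemma~\ref{lem.fixed}, applied again to the algebra whose
set of $\ov K$-points is $M$.

The cohomology of a smooth complete intersection is torsion-free
(\cite[Expos\'e~XI]{SGA7}). So $V=\HH^e(\ov X,\ZZ_p)$ is free, and
$V/pV=\HH^e(\ov X,\FF_p)$. Also $V\ne0$, because the canonical sheaf
$\cO(nD-nq-1)$ of $\ov X$ has nonzero sections. Set $\cE=\End(V)$; by
Poincar\'e duality, $\cE\cong V^{\otimes2}(e)$. Let $\Gamma$ now denote the
image of $\Gal_K$ in $\mathrm{GL}(\cE/p\cE)$. An element of the kernel acts
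on $V/pV$ by a scalar, so by Lemmas \ref{lem.smith} and \ref{lem.fixed}(b)
it acts trivially on $M$. Thus $M$ is a $\Gamma$-module.

The rest is a variant of Burnside's argument on the tensor powers of a
faithful representation. Let groups act on their spaces of functions by
right translation. Embedding the abelian group $M$ in a free
$\Lambda$-module, and sending $\mu\in M$ to the function
$\gamma\mapsto\gamma\mu$, we embed $M$ equivariantly in a finite sum of
copies of $\Map(\Gamma,\Lambda)$.

Choose a basis of $\cE$ containing the identity, and let
$a_{jk}\colon\Gal_K\to\ZZ_p$ be the matrix entries of the action. One of
them is the constant function $1$. If the integers $c_{jk}$ lift the entries
of $\gamma\in\Gamma$, then
\[
\prod_{j,k}\bigl(1-(a_{jk}-c_{jk})^{p-1}\bigr)^{p^{m-1}}
\]
is congruent modulo $p^m$ to the characteristic function of the preimage of
$\gamma$. Choose a multiple $r$ of $(p-1)p^{m-1}$ that is at least the
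degree of these polynomials, and consider the map
\[
\cE^{\otimes r}\otimes\Hom(\cE^{\otimes r},\Lambda)
\longrightarrow\Map(\Gal_K,\Lambda),\qquad
w\otimes\ell\longmapsto\bigl(\sigma\mapsto\ell(\sigma w)\bigr).
\]
It is equivariant when $\Gal_K$ acts on the source through the first factor
only. Its image contains every polynomial of degree at most $r$ in the
$a_{jk}$, and so contains $\Map(\Gamma,\Lambda)$. Hence $M$ is a subquotient
of a finite sum of copies of
\[
\cE^{\otimes r}\otimes\Lambda\cong V^{\otimes2r}\otimes\Lambda(er)
\cong V^{\otimes2r}\otimes\Lambda.
\]
By the K\"unneth formula, $\ov X{}^{2r}$ has torsion-free cohomology, with
$V^{\otimes2r}$ as a direct summand in degree $2er$. So a disjoint union of
copies of $X^{2r}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.crys}]
We use the following form of the comparison theorem: if $f$ is a smooth
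proper morphism of smooth $p$-adic formal schemes over $\cO_{K_0}$, then the
higher direct images of $\ZZ_p$ on the generic fibers are crystalline
(\cite{GR}; for schemes over $\cO_{K_0}$ itself, \cite{Fa} and \cite{Ts}).
The property of being crystalline depends only on the associated
$\QQ_p$-local system.

For (a), apply Theorem~\ref{thm.lattice} to $A=\cO_{K_0}$. For (c), apply it
to the semilocalization of $\cO_K$ at the primes above $p$, and use the
comparison theorem over each completion. In (b) we may suppose the formal
scheme $\spf A$ connected. Then $A$ is a $p$-adically complete regular
noetherian domain, so it satisfies our hypotheses. The finite \'etale covers
of the rigid generic fiber are those of $\spec A[1/p]$, and higher direct
images under proper morphisms commute with analytification
(\cite[Section~3.7]{Hu}). So the lattice $L$ of Theorem~\ref{thm.lattice}
defines a crystalline local system that surjects onto the given one.
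\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.hyp}]
Here $A[1/p]=K$, and $B=K_1$ is generated by one element. So
Lemma~\ref{lem.fixed} gives a smooth hypersurface over $A$ itself, and we
conclude by Lemmas \ref{lem.smith} and \ref{lem.fixed}(b).
\end{proof}

\end{document}
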